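# Counting Layers of Replica Symmetry Breaking in One-Dimensional Spin Glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ising spin-glass chain with couplings decaying as $r^{-\sigma}$ is a standard setting in which to ask how much of the Parisi solution survives outside mean-field theory. It is now known to break replica symmetry in a Gaussian random field for all $1/2<\sigma<1$, but even a single step of breaking has not been excluded. We prove that the number of layers diverges as the temperature $T$ tends to zero, for every such $\sigma$ and every nonzero field strength. We also find the exact exponent of the overlap distribution near $q=1$: the average of $(1-q)^a$ is $O(T)$ if and only if $a>\sigma$. The proofs rest on a log-concavity inequality and use no variational formula.

## 1 Introduction

Parisi's solution [1] of the Sherrington-Kirkpatrick (SK) model predicts a spin-glass phase in a field, organized in infinitely many layers of states. The droplet picture [2] predicts no such phase for short-range systems. The power-law chain of Kotliar, Anderson and Stein [3] interpolates between the two settings, with non-mean-field critical behavior expected for $2/3<\sigma<1$.

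Katzgraber, Hartmann and Young [4] simulated this chain at $\sigma=0.75$. They saw no transition in a random field and found signs of ultrametricity in zero field. They left the number of layers of replica symmetry breaking (RSB) as an open question.

The behavior in a field has since been studied rigorously. Franz [5] proved zero-field order for $1/2<\sigma<1$, and RSB in a field for $\sigma$ up to slightly above $2/3$. Franz, Parisi and Ricci-Tersenghi [6] reached the whole range: at low temperature the variance of $q^2$ is of order $T$. They point out that their result does not distinguish one-step from continuous breaking. For the SK model that distinction has been settled at zero temperature [7] and throughout the spin-glass phase [8]. Those proofs use the Parisi formula, which has no known counterpart for the chain.

Here we answer two questions for the chain in a field.

1. *How likely are two replicas to differ on more than a fraction $\delta$ of the sites?* The probability is at most of order $T\delta^{-\sigma-\varepsilon}$ for every $\varepsilon>0$, and the exponent $\sigma$ cannot be lowered.
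2. *How many layers are there?* For every $n$, $n$-step RSB is impossible at low enough temperature. In the zero-temperature limit there are infinitely many layers.

## 2 Model & Analytical Method

### 2.1 The one-dimensional Ising chain

We place $L\ge4$ spins $S_i=\pm1$ on a ring, with Hamiltonian

$$
\mathcal H=-\sum_{i<j}J_{ij}S_iS_j-\sum_i h_iS_i . \tag{1}
$$

The couplings and fields are independent centered Gaussians with $\operatorname{Var}J_{ij}=r_{ij}^{-2\sigma}$ and $\operatorname{Var}h_i=H^2$. As in [5,6], $r_{ij}$ is the arc distance, which is within a bounded factor of the chord used in [4]. We fix $1/2<\sigma<1$ and $H>0$. Positive constants $c,C$ depend only on $\sigma$, $H$ and, where it appears, $\varepsilon$.

Let $G$ be the Gibbs measure at $\beta=1/T$. The symbols $\mathbb P$ and $\mathbb E$ refer to the disorder together with independent replicas $S^1,S^2,\dots$ drawn from $G$. Let $A(S,S')$ be the set of sites where two configurations differ. We write

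$$
A=A(S^1,S^2),\qquad \tau_i=\mathbf 1\{i\in A\},\qquad d=\frac{|A|}{L}=\frac{1-q}{2}.
$$

As usual, $n$-step RSB means that the limiting law of $d$ is supported on $n+1$ points.

We quote one result on the chain, the overlap-locking bound of Ref. [5, Eq. (14)] (see also [6, Sec. 4]). If $B$ is an arc of $k$ sites and $d_B=|A\cap B|/k$, then for all $L$ and $T$

$$
\mathbb E(d_B-d)^2\le CT\,k^{\sigma-1}. \tag{2}
$$

### 2.2 Analytical method

A *Gaussian system* is any finite system of the form (1) whose couplings and fields are independent centered Gaussians, with arbitrary variances. For a real function $W$ of sets of sites, define

$$
Y_W(S)=\frac{G(S)}{\sum_{S'}G(S')\,e^{-W(A(S,S'))}},\qquad Y_W=\sum_S Y_W(S).
$$

For $W\ge0$, $Y_W$ roughly counts the configurations that dominate once their competitors are penalized by $W$.

Log-concavity of the disorder conditioned on the spins is used in [5,6,9]; Ref. [5] credits Pei, and Aronow and Lopatto. We use it in the following form, which resembles a one-sided, finite-volume version of Panchenko's invariance [10].

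**Lemma 1.** *In every Gaussian system, $\mathbb EY_W\le\exp\mathbb EW(A)$.*

*Proof.* The gauge transformation $J_{ij}\to J_{ij}S_iS_j$, $h_i\to h_iS_i$ preserves the law of the disorder $g$. Hence every term of $Y_{tW}$ has the same mean as the term $S\equiv1$, which equals

$$
\Big(\sum_{A}e^{-\beta E_A(g)-tW(A)}\Big)^{-1}.
$$

Here $E_A$, the energy needed to flip $A$, is linear in $g$. The expression is therefore log-concave in $(g,t)$, and stays so after multiplication by the Gaussian density. Marginals of log-concave functions are log-concave [11], so $t\mapsto\log\mathbb EY_{tW}$ is concave. At $t=0$ it has value $0$ and slope $\mathbb EW(A)$. ∎

For a family $\mathcal A$ of sets, let $G_S(\mathcal A)=G\{S':A(S,S')\in\mathcal A\}$.

**Lemma 2.** *In a Gaussian system, let $S$ be drawn from $G$ and let $\lambda\ge1$.*

*(a) $\mathbb P\big(G_S(\mathcal A)\le e^{-\lambda}\big)\le2e^{-\lambda\mathbb P(A\in\mathcal A)}$.*

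*(b) If $N=|A\cap B|$ for a set of sites $B$, and $m>0$, then*

$$
\mathbb P\big(G_S(N>m)>e^{-\lambda}\big)\le20\lambda\,\mathbb E\min(N/m,1).
$$

*Proof.* (a) Take $W=-\lambda\mathbf 1_{\mathcal A}$ in Lemma 1. On the event in question the denominator of $Y_W(S)$ is at most $2$.

(b) Take $W=4\lambda\min(N/m,1)$. We may assume $\mathbb EW\le1$, since otherwise the bound is trivial. Fix $S$ and let $\tilde G(S')\propto G(S')e^{W(A(S,S'))}$. The triangle inequality for $W$ gives $Y_W(S')\ge\tilde G(S')$, and clearly $Y_W(S')\ge G(S')$.

If $G_S(N>m)>e^{-\lambda}$, then $\tilde G$ gives the set $\{N\le m/2\}$ mass at most $e^{2\lambda}/e^{3\lambda}\le1/2$. Using $G$ inside this set and $\tilde G$ outside, we get $Y_W\ge3/2-G_S(N>m/2)$. Since $Y_W\ge1$ always, the probability in (b) is at most

$$
2\,\mathbb E(Y_W-1)+2\,\mathbb P(N>m/2)\le4\,\mathbb EW+4\,\mathbb E\min(N/m,1). \qquad ∎
$$

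We also integrate out single fields. Let $\mu_\pm$ be the Gibbs measure conditioned on $S_i=\pm1$. Write $G(S_i=1)/G(S_i=-1)=e^{2\beta(h_i-\vartheta_i)}$. Neither $\mu_\pm$ nor $\vartheta_i$ depends on $h_i$. Thus, if $\Phi(S^1,S^2)$ is symmetric and does not depend on $h_i$,

$$
\beta\,\mathbb E[\tau_i\Phi]=\mathbb E\big[\omega_i\,(\mu_+\otimes\mu_-)(\Phi)\big],\qquad
\omega_i=\int\rho_i(h)\,\frac{\beta\,dh}{2\cosh^2\beta(h-\vartheta_i)}, \tag{3}
$$

where $\rho_i$ is the density of $h_i$. If $\operatorname{Var}h_i\ge H^2$, then $\omega_i\le1/H$, and in particular

$$
\mathbb E\tau_i\le T/H. \tag{4}
$$

## 3 Results

### 3.1 How likely are two replicas to be far apart?

Flipping a fraction $\delta$ of the spins changes a typical local field by about $\delta^\sigma$, the coupling to the nearest flipped spin. Marginal stability [12] suggests that such excitations have gaps of this order, so that they are active with probability $T\delta^{-\sigma}$. At $\sigma=1/2$ this is the low-temperature scaling expected in the SK model [13]. This heuristic plays no role in the proofs, but it gives the correct exponent.

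**Theorem 1.** *For every $\varepsilon>0$, and all $L$, $T>0$ and $0<\delta\le1$,*

$$
\mathbb E\min(d,\delta)\le CT\,\delta^{1-\sigma-\varepsilon},\qquad\text{and hence}\qquad\mathbb P(d\ge\delta)\le CT\,\delta^{-\sigma-\varepsilon}.
$$

We first prove a local version. A *window* in a Gaussian system is a set $B$ of spins, labeled by consecutive integers, such that $\operatorname{Var}h_i\ge H^2$ and $\operatorname{Var}J_{ij}\ge|i-j|^{-2\sigma}$ for $i,j\in B$. Arcs of the ring are windows, and so are subintervals of windows.

**Proposition.** *Let $0<\varepsilon<1$. For every window $B$ of $k$ sites in any Gaussian system, and all $T,m>0$, the count $N=|A\cap B|$ satisfies*

$$
\beta\,\mathbb E\min(N,m)\le C\,m^{1-\sigma}k^{\sigma+\varepsilon}. \tag{5}
$$

The closest earlier statement is that disagreements come in large groups [6, Secs. 4 and 5]. We borrow three ideas from that argument: tuning two parameters to a three-way tie, detecting the tie by integration by parts, and shifting the couplings in a direction that depends on the spins. The new ingredient is Lemma 1 with a saturating penalty. It makes the losses small enough to compare the best constant in (5) with itself, which yields the sharp exponent.

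*Proof.* Fix $T$, and let $Q$ be the best constant in (5) over all systems, windows and $m$. It is finite, since $Q\le\beta$. Suppose $Q\ge1$, and choose a system, a window and $m$ with

$$
f:=\beta\,\mathbb E\min(N,m)\ge\tfrac12Q\,m^{1-\sigma}k^{\sigma+\varepsilon}. \tag{6}
$$

We may take $1\le m\le k$, because $f/m^{1-\sigma}$ increases for $m\le1$ and decreases for $m\ge k$. By (4), $Q\le2k/H$. It is therefore enough to reach a contradiction for all $k\ge k_0(\sigma,H,\varepsilon)$. Below, $k$ is large in this sense.

Set

$$
y=\frac fm,\qquad u=k^{\varepsilon^2/10},\qquad\lambda=\frac{u\beta}{y},\qquad M=u^3m .
$$

Then $k^\varepsilon/2\le y\le\beta$, so $\lambda\ge u$ and $T\lambda=u/y\le1$. By the definition of $Q$,

$$
\beta\,\mathbb E\min(N,m')\le2f\,(m'/m)^{1-\sigma}\qquad\text{for all }m'>0. \tag{7}
$$

In particular $\beta\,\mathbb P(N>16m)\le y/2$, and so

$$
\beta\,\mathbb E\big[N\mathbf 1\{N\le16m\}\big]\ge f/2. \tag{8}
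$$

**Step 1: many sites belong to small, cheap excitations.** Draw $S$ from $G$, and let

$$
\mathcal C=\{i\in B:\ G_S(i\in A,\ N\le16m)\ge2e^{-\lambda}\}.
$$

We claim that $\mathbb P(|\mathcal C|\ge128m)\ge2^{-7}$.

Let $I\subset B$ contain each site independently with probability $p=2^{-14}/m$. Put

$$
\mathcal A_I=\{A\cap I\ne\emptyset,\ N\le16m\},\qquad\varphi(I)=\mathbb P(A\in\mathcal A_I).
$$

Let $\pi_i=\mathbb P(i\in A,\ N\le16m)$ and $s=p\sum_{i\in B}\pi_i$. By (8), $s\ge2^{-15}Ty$, and by (4), $\pi_i\le T/H\le s$. Averaging over $I$,

$$
\mathbb E_I\varphi\ge s/2,\qquad\mathbb E_I\varphi^2\le\mathbb E_I\Big(\sum_{i\in I}\pi_i\Big)^2\le2s^2 .
$$

The Paley-Zygmund inequality shows that $\varphi(I)\ge s/4$ with probability at least $1/32$. For such $I$, Lemma 2(a) gives

$$
\mathbb P\big(G_S(\mathcal A_I)\le e^{-\lambda/2}\big)\le2\exp(-2^{-18}u)\le1/2 .
$$

If $I$ misses $\mathcal C$, then $G_S(\mathcal A_I)\le2ke^{-\lambda}\le e^{-\lambda/2}$. Hence $I$ meets $\mathcal C$ with probability at least $2^{-6}$. That probability is also at most $\mathbb P(|\mathcal C|\ge128m)+128mp$, which proves the claim.

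Write $h_i=h_i'+x_i$ for $i\in B$, where $x_i$ is an independent Gaussian part of variance $H^2$. Each of the following holds with probability tending to one as $k\to\infty$.

- $G_S(N>M)\le e^{-3\lambda}$. By Lemma 2(b) and (7), this fails with probability at most $120u^{1-3\sigma}$.
- $G_S(i,j\notin A)\ge e^{-\lambda}$ for all $i,j\in B$. This fails with probability at most $4k^2e^{-\lambda}$.
- $|x_i|\le y/u$ for all $i\in B$.

So with probability at least $2^{-8}$ all three hold and $|\mathcal C|\ge128m$. On this event, call an ordered pair $(i,j)$ in $B$ *good* if

$$
G_S(i\in A,\ j\notin A)\ge e^{-\lambda}\quad\text{and}\quad G_S(j\in A,\ i\notin A)\ge e^{-\lambda}.
$$

For $i\in\mathcal C$, at most $32m$ sites $j$ satisfy $G_S(i,j\in A,\ N\le16m)>\frac12G_S(i\in A,\ N\le16m)$. There are thus at least $|\mathcal C|^2-64m|\mathcal C|$ good pairs. The expected number of good pairs is at least $m^2$.

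**Step 2: good pairs produce three-way ties.** Let

$$
t_{ij}=\mathbb P\big(i,j\in A,\ N\le2M,\ S^3_iS^3_j\ne S^1_iS^1_j\big).
$$

We show that $\mathbb P((i,j)\text{ is good})\le C\lambda^2t_{ij}$.

Call the four values $e$ of $(S_i,S_j)$ sectors, and let $w_e$ be their Gibbs weights. Write $e^i,e^j,e^{ij}$ for $e$ with the indicated spins flipped. Call $e$ a *corner* if both of the following hold:

- $w_ew_{e^{ij}}\le w_{e^i}w_{e^j}$;
- independent samples from the sectors $e^i$ and $e^j$ differ on at most $2M$ sites of $B$ with probability at least $1/4$.

Being a corner does not depend on $x_i$ or $x_j$.

Suppose $(i,j)$ is good, and let $o$ be the sector of $S$. Then $w_o,w_{o^i},w_{o^j}\ge e^{-\lambda}$. If $w_ow_{o^{ij}}\le w_{o^i}w_{o^j}$, take $e=o$. Otherwise $w_{o^{ij}}\ge e^{-2\lambda}$, and we take $e=o^i$. In both cases the first condition holds and $w_e,w_{e^i},w_{e^j}\ge e^{-2\lambda}$. Since $G_S(N>M)\le e^{-3\lambda}$, a sample from $e^i$ or $e^j$ is within distance $M$ of $S$ on $B$ with probability at least $1/2$. So $e$ is a corner.

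Now condition on all the disorder except $x=(x_i,x_j)$, and fix a corner $e$. Let $x^*$ be the point where $w_e=w_{e^i}=w_{e^j}$. We have $|\log(w_e/w_{e^i})|=2\beta|x_i-x_i^*|$, and likewise for $j$. A good pair associated with $e$ therefore requires

$$
|x-x^*|_\infty\le T\lambda=u/y\quad\text{and}\quad|x|_\infty\le y/u .
$$

If these conditions are compatible, the Gaussian density varies by a bounded factor on the square $|x-x^*|_\infty\le T\lambda$. Their probability is then at most $C\lambda^2$ times that of the smaller square $|x-x^*|_\infty\le T$.

On the smaller square $w_e,w_{e^i},w_{e^j}\ge c$, by the first corner condition. So with probability at least $c$, the replicas $S^1,S^2,S^3$ lie in $e^i,e^j,e$ respectively and $N\le2M$. This event contributes to $t_{ij}$. Summing over $e$ proves the assertion, and Step 1 gives

$$
\sum_{i\ne j}t_{ij}\ge c\,m^2/\lambda^2=c\,T^2f^2/u^2. \tag{9}
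$$

**Step 3: ties bias the couplings.** Let $v=k^{-2\sigma}$. For $i,j\in B$, write $J_{ij}=J'_{ij}+\gamma_{ij}$, where $\gamma_{ij}$ is an independent Gaussian part of variance $v$. Define

$$
X=\mathbf 1\{N\le2M\}\sum_{\substack{i<j\\ i,j\in A\cap B}}\gamma_{ij}S^1_iS^1_j .
$$

For $i,j\in A$ we have $S^1_iS^1_j=S^2_iS^2_j$. Integration by parts in $\gamma_{ij}$ therefore produces the factor $\beta v\,(2-2S^1_iS^1_jS^3_iS^3_j)$. By (9),

$$
\beta\,\mathbb EX=4\beta^2v\sum_{i<j}t_{ij}\ge c\,vf^2/u^2. \tag{10}
$$

**Step 4: the bias cannot be that large.** Divide $B$ into $n=\lceil k^\varepsilon\rceil$ intervals $B_1,\dots,B_n$ of length at most $2k/n$. To a pair of configurations with $1\le N\le2M$ assign the *type*

$$
\alpha=(\alpha_1,\dots,\alpha_n),\qquad\alpha_\ell=\big\lceil n|A\cap B_\ell|/(2M)\big\rceil .
$$

Since $\sum_\ell\alpha_\ell\le2n$, there are at most $\binom{3n}{n}\le8^n$ types. Put $M_\ell=2M\alpha_\ell/n$, so that $\sum_\ell M_\ell\le4M$. For any set $A'$ define

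$$
\Pi_\alpha(A')=\sum_\ell\min(|A'\cap B_\ell|,M_\ell).
$$

If the pair has type $\alpha$, then $|A'\cap A\cap B|\le\Pi_\alpha(A')$.

Fix $i\in B$. The conditioned measures $\mu_\pm$ are Gibbs measures of Gaussian systems on the remaining spins, with fields $h_j\pm J_{ij}$. In these systems each $B_\ell\setminus\{i\}$ is a union of at most two windows. The definition of $Q$, concavity and (6) give, for two replicas of either system,

$$
\beta\,\mathbb E\,\Pi_\alpha\le2Q\Big(\frac{2k}{n}\Big)^{\sigma+\varepsilon}\sum_\ell M_\ell^{1-\sigma}\le Cu^3f\,n^{-\varepsilon}=:\Theta. \tag{11}
$$

The factor $n^{-\varepsilon}$ is what will produce the contradiction.

Fix configurations $S^1,S^2$ of type $\alpha$ with $S^1_i=1$ and $S^2_i=-1$. Define the vector

$$
V_{jl}=N^{-1}S^1_jS^1_l\,\mathbf 1\{j,l\in A\cap B\},\qquad j<l .
$$

Then $\gamma\cdot V=X/N$ and $|V|^2\le1/2$. Moreover

$$
V(S):=\sum_{j<l}V_{jl}S_jS_l=\frac1{2N}\Big(\sum_{j\in A\cap B}S_j^1S_j\Big)^2-\frac12 ,
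$$

so $|V(S)-V(S')|\le2\Pi_\alpha(A(S,S'))$ for all $S,S'$.

Let $t=\sqrt{vn}$, $\gamma'=\gamma-tV$ and $W=2\beta t\,\Pi_\alpha$. Replacing $\gamma$ by $\gamma'$ changes the ratio of any two Gibbs weights by a factor between $e^{-W}$ and $e^{W}$. Writing $Y^\pm$ for the quantities of Sec. 2.2 built from $\mu_\pm$, we obtain

$$
\mu_\pm(S;\gamma)\le Y^\pm_W(S;\gamma'),\qquad Y^\pm_W(\gamma')\le Y^\pm_{2W}(\gamma). \tag{12}
$$

For $z\ge0$ put $Z=4t\Theta+3n+z$. Let $\mathcal E$ be the event that $Y^\pm_{2W}(\gamma)\le e^Z$ for both signs and all types. By Lemma 1, (11) and Markov's inequality,

$$
\mathbb P(\mathcal E^c)\le2\cdot8^ne^{4t\Theta-Z}\le e^{-z}.
$$

Changing variables from $\gamma$ to $\gamma'$ and using (12),

$$
\mathbb E\big[\mathbf 1_{\mathcal E}\,\mu_+(S^1)\mu_-(S^2)\,e^{t\gamma\cdot V/v}\big]
\le e^{t^2/4v}\,\mathbb E\big[Y^+_W(S^1)\,Y^-_W(S^2)\,\mathbf 1\{Y^+_W,Y^-_W\le e^Z\}\big].
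$$

Summed over all pairs of all types, the right side is at most $8^ne^{n/4+2Z}$. Hence, for replicas drawn from $\mu_+\otimes\mu_-$ and on average over the disorder, the event

$$
X/N>8v\Theta+10\sqrt{vn}+3z\sqrt{v/n}
$$

has probability at most $2e^{-z}$.

Set $x_0=8v\Theta+13\sqrt{vn}$. Integrating over $z\ge n$ shows that $(X/N-x_0)_+$ has mean at most $6\sqrt v\,e^{-n}$ under this law. Now write $X=\sum_{i\in B}\tau_iX/N$ and apply (3) and (7):

$$
\beta\,\mathbb EX\le x_0\,\beta\,\mathbb E\min(N,2M)+Ck\sqrt v\,e^{-n}\le4u^3f\,x_0+Ck\sqrt v\,e^{-n}. \tag{13}
$$

Compare (10) with (13), using $f\sqrt v\ge k^\varepsilon/2$ and $f\ge1$. This gives

$$
c\le C\big(u^8n^{-\varepsilon}+u^5\sqrt n\,k^{-\varepsilon}+u^2ke^{-n}\big).
$$

All three terms tend to zero as $k\to\infty$, which is the required contradiction. ∎

*Proof of Theorem 1.* Let $\psi(x)=\delta(1-e^{-x/\delta})$. For $x\ge0$ we have $\frac12\min(x,\delta)\le\psi(x)\le\min(x,\delta)$ and $\psi''\ge-1/\delta$. For an arc $B$, translation invariance gives $\mathbb E[d_B\mid d]=d$. Taylor's formula then yields

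$$
\mathbb E\psi(d)\le\mathbb E\psi(d_B)+\frac1{2\delta}\,\mathbb E(d_B-d)^2 .
$$

Let $B$ have $k=\min(L,\lceil\delta^{-2/(1-\sigma)}\rceil)$ sites. The last term vanishes if $k=L$, and otherwise is at most $CT\delta$ by (2). By the Proposition with $m=\delta k$, the first term is at most $CT\delta^{1-\sigma}k^\varepsilon$. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

### 3.2 How many layers of replica symmetry breaking are there?

Theorem 1 says that reversing a spin rarely leaves the rest of the system almost unchanged. We now show that this can only happen if there are excitations at ever smaller distances. Without them, a weakly coupled spin could be reversed at no cost to the other spins.

**Theorem 2.** *There are $c,\delta_0>0$ with the following property. For $0<\delta\le\delta_0$ put $\delta'=\exp(-\delta^{-3/(2\sigma-1)})$. If $T\le\delta'$ and $L\ge1/\delta'$, then*

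$$
\mathbb E\big[d^\sigma\,\mathbf 1\{\delta'<d\le\delta\}\big]\ge cT .
$$

*Proof.* Put $\Delta=\sqrt{\delta'}$ and $R=\lceil\delta^{-2/(2\sigma-1)}\rceil$. Single out site $0$, and let $J=(J_{0j})_{j\ne0}$ and $h=(h_j)_{j\ne0}$.

Let $\Gamma_b$ be the Gibbs measure of the other spins, with their mutual couplings and with fields $b$. Let $F(b)$ be $T$ times the logarithm of its partition function; $F$ is convex. In the notation of (3),

$$
\mu_\pm=\Gamma_{h\pm J},\qquad\vartheta_0=\tfrac12\big[F(h-J)-F(h+J)\big].
$$

**Step 1: comparison with the full ring.** By gauge symmetry, the magnetizations $\partial_jF(h)$ at distinct sites are orthogonal. So $\mathbb E(\xi\cdot\nabla F(h))^2\le|\xi|^2$ for every fixed vector $\xi$. For $0\le s\le1$, the density of $h+s\xi$ relative to $h$ has second moment at most $e^{|\xi|^2/H^2}$. By Cauchy-Schwarz and integration over $s$,

$$
\mathbb E|F(h+\xi)-F(h)|\le|\xi|\,e^{|\xi|^2/2H^2}. \tag{14}
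$$

Let $\tilde J$ be an independent copy of $J$, and choose $K_0=K_0(\sigma)$ with $\mathbb P(|\tilde J|\le K_0)\ge1/2$. Let $\mathcal G$ be the event that

- $|\tilde J|\le K_0$, $|J\cdot h|\le K$ and $|\tilde J\cdot h|\le K$;
- $|F(h+\xi)-F(h)|\le K$ for the four vectors $\xi=\pm J$ and $\xi=\pm J-2\tilde J$.

By (14) we can fix $K=K(\sigma,H)$ so that $\mathbb P(\mathcal G\mid J)\ge1/4$ whenever $|J|\le1$. On $\mathcal G$ we have $|\vartheta_0|\le K$, and hence $\omega_0\ge c$, since $T\le1$.

We claim that for $|J|\le1$, $|t|\le1$ and any fixed function $\Phi\ge0$ of two configurations of the other spins,

$$
\mathbb E\big[\mathbf 1_{\mathcal G}\,\Gamma_{h+tJ}^{\otimes2}(\Phi)\,\big|\,J\big]\le C\,\mathbb E\,\Phi(S^1,S^2). \tag{15}
$$

The right side refers to the original ring, with fresh disorder.

To see this, build a ring in which site $0$ has couplings $\tilde J$ and an independent field $h_0$, and the other sites have fields $h+\xi$ with $\xi=tJ-\tilde J$. Given $S_0=1$, its Gibbs measure is $\Gamma_{h+tJ}$. On $\mathcal G$, convexity gives

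$$
F(h+tJ-2\tilde J)\le F(h)+K,\qquad F(h+tJ)\ge F(h)-K .
$$

So $S_0=1$ has Gibbs probability at least $1/2$ on the independent event $h_0\ge K$. Finally, the density of the disorder of this ring relative to the original one is $\exp(\xi\cdot h/H^2+|\xi|^2/2H^2)$, which is bounded on $\mathcal G$. This proves (15).

**Step 2: the effect of reversing spin 0.** Let

$$
\Psi(S,S')=\min\Big(\frac{|A(S,S')\setminus\{0\}|}{L\Delta},\,1\Big).
$$

It satisfies the triangle inequality, so $\phi(S)=\mu_-(\Psi(S,\cdot))$ obeys $|\phi(S)-\phi(S')|\le\Psi(S,S')$. The derivative of $\Gamma_{h+tJ}(\phi)$ in $t$ is $\beta$ times the covariance of $\phi$ and $J\cdot S$. Therefore

$$
(\mu_+\otimes\mu_-)(\Psi)\le\mu_-^{\otimes2}(\Psi)+\frac\beta2\int_{-1}^1\Gamma_{h+tJ}^{\otimes2}\big(\Psi\,|J\cdot(S-S')|\big)\,dt. \tag{16}
$$

For a constant $0<\eta\le1/2$ to be chosen, let $\mathcal N$ be the event that

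$$
|J_{0j}|\le\frac{\eta}{2R}\ \text{ for }0<r_{0j}\le R,\qquad\sum_{r_{0j}>R}J_{0j}^2\le\frac14 .
$$

On $\mathcal N$ we have $|J|\le1$. For large $R$ the second condition has probability at least $1/2$, and $\mathbb P(\mathcal N)\ge(c\eta/R)^{2R}$. For fixed $S^1,S^2$, averaging over $J$ given $\mathcal N$ gives

$$
\mathbb E\big[\,|J\cdot(S^1-S^2)|\ \big|\ \mathcal N\big]\le\frac\eta R\sum_{0<r_{0j}\le R}\tau_j+3\Big(\sum_{r_{0j}>R}r_{0j}^{-2\sigma}\tau_j\Big)^{1/2}. \tag{17}
$$

In the original ring $\mathbb E[\tau_j\mid d]=d$. We bound the conditional mean of the square root in (17) in two ways.

- Jensen's inequality gives the bound $CR^{1/2-\sigma}\sqrt d$.
- Split the sum at distance $1/d$. The near part contributes at most $d\sum_{r_{0j}\le1/d}r_{0j}^{-\sigma}\le Cd^\sigma$. By Jensen's inequality, the far part also contributes at most $Cd^\sigma$.

Define

$$
\kappa(d)=\min(d/\Delta,1)\,\min\big(d^\sigma,\ R^{1/2-\sigma}\sqrt d\,\big).
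$$

Combining (15)–(17) with (4) and $\Psi\le\min(d/\Delta,1)$,

$$
\mathbb E\big[\mathbf 1_{\mathcal G}\,(\mu_+\otimes\mu_-)(\Psi)\,\big|\,\mathcal N\big]\le C_1\big(T/\Delta+\eta+\beta\,\mathbb E\kappa(d)\big), \tag{18}
$$

where $C_1=C_1(\sigma,H)$. Fix $\eta$ so that $C_1\eta\le1/16$.

**Step 3: conclusion.** Since $L\ge1/\Delta$, we have $\tau_0(1-\Psi)\le\tau_0\mathbf 1\{d\le2\Delta\}$. Translation invariance and Theorem 1 give

$$
\beta\,\mathbb E[\tau_0(1-\Psi)]\le\beta\,\mathbb E\min(d,2\Delta)\le C\Delta^{(1-\sigma)/2}.
$$

On the other hand, restrict the right side of (3) to $\mathcal N\cap\mathcal G$ and use (18):

$$
\beta\,\mathbb E[\tau_0(1-\Psi)]\ge c\,\mathbb P(\mathcal N)\Big(\frac3{16}-\frac{C_1T}{\Delta}-C_1\beta\,\mathbb E\kappa(d)\Big).
$$

As $\delta\to0$, $R\log R=o(\log(1/\Delta))$, so $\Delta^{(1-\sigma)/2}/\mathbb P(\mathcal N)\to0$. Also $T/\Delta\le\Delta\to0$. For small $\delta$ it follows that

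$$
\beta\,\mathbb E\kappa(d)\ge\frac1{8C_1}.
$$

For $d>\delta$ we have $\kappa(d)\le\sqrt\delta\,d$. For $d\le\delta'$ we have $\kappa(d)\le\Delta^{2\sigma-1}d$. Since $\beta\,\mathbb Ed\le1/H$, these two ranges contribute $o(1)$. On the remaining range $\kappa(d)\le d^\sigma$, which proves the theorem. ∎

Let $P_T$ denote any limit point, as $L\to\infty$, of the law of $d$. Let $q_{\rm EA}=1-2\min\operatorname{supp}P_T$ be the largest overlap.

**Corollary.** *For all $1/2<\sigma<1$ and $H>0$:*

1. *For each $n$ there is $T_n>0$ such that, for $T\le T_n$, the support of $P_T$ has at least $n$ points. More precisely, there are $n$ disjoint intervals, independent of $T$, each of weight at least $cT$.*
2. *If $a>\sigma$, then $\mathbb E(1-q)^a\le C_aT$ for all $L$ and $T$. If $0<a\le\sigma$, then*
$$
\lim_{T\to0}\ \liminf_{L\to\infty}\ T^{-1}\,\mathbb E(1-q)^a=\infty .
$$
3. *The measures $P_T/T$ have vague limit points $\nu$ on $(0,1]$ as $T\to0$. Each has infinite support, accumulating at $d=0$, and*
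$$
\limsup_{\delta\to0}\frac{\log\nu((\delta,1])}{\log(1/\delta)}=\sigma .
$$
4. *For every $\varepsilon>0$ and small $T$, $1-q_{\rm EA}\le CT^{1/\sigma-\varepsilon}$.*

*Proof.* Starting from $\delta_0$, define $\delta_{j+1}=\delta_j'/2$. The intervals $I_j=[\delta_j',\delta_j]$ are disjoint. If $T\le\delta_n'$ and $L$ is large, Theorem 2 gives $\mathbb E[d^\sigma\mathbf 1\{d\in I_j\}]\ge cT$ for all $j\le n$. The intervals are closed, so the bound passes to $P_T$. This proves item 1 and the second half of item 2. The first half follows by integrating the tail bound of Theorem 1.

That tail bound also gives the existence of $\nu$ and the estimate $\nu((\delta,1])\le C\delta^{-\sigma-\varepsilon}$. Each $I_j$ contributes at least $c$ to $\int x^\sigma\,\nu(dx)$, so this integral diverges. Hence no exponent below $\sigma$ is possible, and item 3 follows.

Finally, Theorem 1 gives $\mathbb P(d\le\delta)\ge1/2$ for $\delta=(2CT)^{1/(\sigma+\varepsilon)}$, which proves item 4. ∎

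## 4 Future directions

The lower bound of Theorem 2 is proved on widely separated scales, so the resulting temperatures $T_n$ are extremely small. We expect $\mathbb P(d>\delta)$ to be of order $T\delta^{-\sigma}$ for all $T^{1/\sigma}\ll\delta\ll1$, but we have not proved this.

We also have not shown that the support is infinite at a fixed positive temperature, and our count of layers makes no statement about ultrametricity. The Gaussian field is used throughout as a tuning parameter, so zero field and uniform fields are not covered.

## 5 Concluding remarks

In a Gaussian field of any strength, the power-law chain has an overlap distribution whose number of layers grows without bound on cooling. The layers accumulate at $q=1$ with an exponent equal to $\sigma$. This holds throughout $1/2<\sigma<1$, including the value $\sigma=0.75$ simulated in [4]. The infinite hierarchy of the zero-temperature Parisi solution therefore persists in the range where the critical behavior is not expected to be mean-field.

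## References

1. G. Parisi, Phys. Rev. Lett. **43**, 1754 (1979).
2. D. S. Fisher and D. A. Huse, Phys. Rev. Lett. **56**, 1601 (1986).
3. G. Kotliar, P. W. Anderson and D. L. Stein, Phys. Rev. B **27**, 602 (1983).
4. H. G. Katzgraber, A. K. Hartmann and A. P. Young, *New Insights from One-Dimensional Spin Glasses*, arXiv:0803.3417.
5. S. Franz, *Phase transitions in 1D spin glass models with power law interactions with and without a random field*, arXiv:2612.43423.
6. S. Franz, G. Parisi and F. Ricci-Tersenghi, *Replica symmetry breaking in long-range spin glasses: the Dyson hierarchical model and the one-dimensional ring, with and without a random field*, arXiv:2612.47081.
7. A. Auffinger, W.-K. Chen and Q. Zeng, Comm. Pure Appl. Math. **73**, 921 (2020).
8. P. Lopatto, arXiv:2607.11756 and arXiv:2610.00127.
9. J. Boursier and J.-C. Mourrat, arXiv:2610.18350.
10. D. Panchenko, Ann. of Math. **177**, 383 (2013).
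11. A. Prékopa, Acta Sci. Math. (Szeged) **34**, 335 (1973).
12. M. Müller and M. Wyart, *Marginal Stability in Structural, Spin and Electron Glasses*, arXiv:1406.7669.
13. G. Parisi and G. Toulouse, J. Physique Lett. **41**, L361 (1980); S. Pankov, Phys. Rev. Lett. **96**, 197204 (2006).
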